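\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\pp}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Mirror symmetry including non-polynomial deformations]
{Mirror symmetry for Calabi-Yau hypersurfaces including the non-polynomial deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Deformations, Calabi-Yau threefolds, toric varieties, Gromov-Witten invariants.}
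\subjclass[2020]{Primary: 14J33, 14M25}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction.}

A four-dimensional reflexive polytope determines a pair of Calabi-Yau threefolds $X$ and $X^\circ$, both of them hypersurfaces in toric varieties (see \cite{b}). Mirror symmetry predicts that the genus zero Gromov-Witten invariants of $X$ are computed by the periods of the deformations of $X^\circ$. The mirror theorems of \cite{g,lly,i} prove this for the K\"ahler classes of $X$ that come from the ambient space and for the ``polynomial'' deformations of $X^\circ$. In general these form only a part of the two moduli spaces, because $X$ has non-toric divisors and $X^\circ$ has deformations that leave its ambient space. In this paper, we construct one algebraic family containing all small deformations of $X^\circ$, and we prove the genus zero mirror theorem in all of the moduli. No condition is imposed on the polytope. The large complex structure limit that we construct corresponds to a particular birational model of $X$. The other models, $X$ included, are reached from it by analytic continuation. We do not compare integral structures.

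A linear correspondence between the missing divisors and the missing deformations, extending the monomial-divisor map of \cite{agm}, was proposed by Mavlyutov in \cite{m2}. In \cite{m3}, he integrated a basis of the non-polynomial deformations, one vector at a time, by regluing the ambient toric variety. In \cite{m4}, he combined the deformations attached to a single edge of the polytope into a family of complete intersections, and pointed out that the construction does not treat all edges together. In examples, the missing moduli have been made toric by changing the polytope (see \cite{bkk}).

We do not look for a better toric model. Instead, we blow up the ambient space of $X$ along the non-toric divisors. If one of them is left out for each edge, the result is weak Fano after some explicit flips. The rational curves through a general point of this fourfold are solutions of a simple system of equations. We show that the numbers of solutions give both the first term of the mirror series of $X$ and the fundamental period of a complete family of deformations of $X^\circ$. A monodromy argument then extends this one identity to all periods.

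Several of our tools originate elsewhere. Non-toric blow-ups, theta functions, and the idea that curve counts define the trace on a mirror algebra come from \cite{ghk,gs,ag}. For smooth affine log Calabi-Yau varieties containing a torus, the analogues of Theorem~\ref{t:theta} and Lemma~\ref{l:bound} are due to Keel and Yu \cite{ky}. Our open varieties may contain complete curves, so we give direct proofs. For Fano varieties, identities like Theorem~\ref{t:period} appear in \cite{ma,j}. Lemma~\ref{l:coll} was suggested by the use of differential forms in \cite{dd}, and Lemma~\ref{l:rank} is a version of the Laplace transform studied in \cite{imm}.

The paper is organized as follows. Section 1 recalls the two kinds of moduli and states the main theorem. Section 2 builds theta functions from rational curves in a torus, and Section 3 uses them to construct the family. In Section 4, we construct the weak Fano fourfold, and in Section 5 we count its curves through a point. Section 6 matches the periods with the Gromov-Witten invariants.

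\section{Toric and non-toric moduli of Calabi-Yau hypersurfaces.}\label{s:1}

This section fixes the notation, describes the non-toric divisors and the non-polynomial deformations, and states our result. General references are \cite{b,ck}.

Let $N$ and $M$ be dual lattices of rank 4, and let $\Delta\subset M_\RR$, $\Delta^*\subset N_\RR$ be dual reflexive polytopes. We write $\chi^m$ for the characters of $T=N\otimes\CC^*$, and $z^p$, $p\in N$, for those of the dual torus. Choose a projective simplicial fan which refines the fan over the faces of $\Delta^*$ and whose rays are spanned by all nonzero lattice points $u\in\Delta^*$. Its toric variety $\pp$, with toric divisors $D_u$, is smooth outside the torus fixed points. It maps to a Fano toric variety $\bar\pp$, whose orbits correspond to the faces of $\Delta$. A very general Laurent polynomial $f$ with Newton polytope $\Delta$ defines a smooth Calabi-Yau threefold $X\subset\pp$. Exchanging the polytopes gives $X^\circ\subset\pp^\circ$, and
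$$h:=h^{1,1}(X)=h^{2,1}(X^\circ).$$

Call an edge $\theta$ of $\Delta$ {\it special} if its lattice length $k=k_\theta$ is at least 2 and the dual 2-face $\theta^*$ has interior lattice points. These points $v$ will be called special too. The lattice points of $\theta$ are $\mu_i=\mu_0+iw$, $0\le i\le k$, with $w=w_\theta$ primitive. We have $\langle m,v\rangle=-1$ for $m\in\theta$, and $\langle m,v\rangle\ge0$ for the other lattice points of $\Delta$. The part of $f$ supported on $\theta$ is a constant times
$$\chi^{\mu_0}(\chi^w-\lambda_{\theta,1})\cdots(\chi^w-\lambda_{\theta,k}).$$
So $D_v\cap X$ is a disjoint union of $k$ smooth toric surfaces $Z_{v,j}$, where $Z_{v,j}$ lies over the point $p_{\theta,j}\in\bar\pp$ given by $\chi^w=\lambda_{\theta,j}$. All other $D_u\cap X$ are irreducible or empty, and the components of all these divisors span $H^2(X,\QQ)$. Put
$$\cE=\{(v,j):\ v\text{ is special},\ 1\le j\le k-1\}.$$

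On the mirror side, let $\partial_m$ be the vector field $z^p\mapsto\langle m,p\rangle z^p$. For $0<i<k$, the complements of $\bigcup_{i'>i}D_{\mu_{i'}}$ and of $\bigcup_{i'<i}D_{\mu_{i'}}$ cover $\pp^\circ$. The field $z^v\partial_{\mu_i}$ is regular on their intersection and defines a class $c_{v,i}\in H^1(\pp^\circ,\cT_{\pp^\circ})$. We set $c_{v,0}=0$. The following is a consequence of \cite[Theorem~7.1]{m1}, worked out in \cite[Sections~1 and~3]{m3}.

\begin{pr}\label{p:mav}
For a general $X^\circ$, the image of the map $H^1(X^\circ,\cT_{X^\circ})\to H^1(X^\circ,\cT_{\pp^\circ}|_{X^\circ})$ is spanned by the restrictions of the classes $c_{v,i}$.
\end{pr}

If $N_\beta$ are the genus zero Gromov-Witten invariants of a Calabi-Yau threefold $X$, its $J$-function is
$$J_X(\tau)=e^{\tau}\Bigl(1+\sum_{\beta\ne0}N_\beta\,e^{\tau\cdot\beta}\,([\beta]-2[\mathrm{pt}])\Bigr)\in H^{\rm even}(X,\CC),\qquad\tau\in H^2(X,\CC).$$
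The A-model variation of Hodge structure is given by the filtration whose step $F^p$ is spanned by the derivatives of $J_X$ of order at most $3-p$.

\begin{thm}\label{t:main}
Let $\Delta$ be any four-dimensional reflexive polytope.

{\rm (a)} There is a smooth projective family $\mathcal Y\to B$ over a Zariski open subset of the affine space with coordinates $a_e$, $e\in\cE$, and $b_u$, $0\ne u\in\Delta^*\cap N$, with the following property. Its fiber at a general point of $\{a=0\}$ is the hypersurface $X^\circ=\{\sum b_uz^u=1\}$, and the Kodaira-Spencer map at this point is onto $H^1(X^\circ,\cT_{X^\circ})$.

{\rm (b)} There are a smooth projective Calabi-Yau threefold $X^+$ birational to $X$, a basis $H_1,\dots,H_h$ of $H^2(X^+,\QQ)$ consisting of ample classes, a monomial map from a punctured polydisc $\{0<|q_1|,\dots,|q_h|<\epsilon\}$ to $B$, and a holomorphic mirror map
$$\tau(q)=H_1\log q_1+\cdots+H_h\log q_h+O(q)$$
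such that $J_{X^+}(\tau(q))$ converges, and its components are the periods of a holomorphic $3$-form on $Y_q$ over a flat basis of $H_3(Y_q,\CC)$. This identifies the A-model variation of Hodge structure of $X^+$ with $H^3(Y_q,\CC)$, and their pairings up to a constant factor.
\end{thm}

Both parts of the proof use the following Laurent polynomials. For an end point $m$ of a special edge $\theta$, let $g_{\theta,m}$ be the monomial multiple of $\prod_{j<k}(\chi^w-\lambda_{\theta,j})$ which is supported on $\theta$ and contains $\chi^m$ with coefficient 1. For every lattice point $m\in\Delta$ not interior to a special edge, put
$$f_m=\chi^m+\sum_{\theta\ni m}(g_{\theta,m}-\chi^m),$$
where the sum is over special edges. The $f_m$ form a basis of the space of polynomials supported on $\Delta$ whose part on each special edge vanishes at $\chi^w=\lambda_{\theta,j}$ for all $j<k$. This space contains $f$, and we may regard the $\lambda_{\theta,j}$, $j<k$, as independent very general constants.

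\begin{lem}\label{l:trdeg}
The $f_m$ generate a field of transcendence degree $4$.
\end{lem}

\begin{proof}
Order $M$ by a general linear form. For a vertex $m$, the highest exponent of $f_m$ is either $m$ or $\frac1km+(1-\frac1k)m'$, where $m'$ is a higher vertex. By descending induction, the span of these exponents contains all vertices. So four of the $f_m$ have algebraically independent leading monomials.
\end{proof}

\section{Rational curves in a torus and theta functions.}\label{s:2}

Here, we count the solutions of an explicit system of equations and show that the counts are the constant terms of products of certain series. In this section $N$ may have any rank, and $\cE$ is any finite set with data
$$0\ne v_e\in N,\qquad 0\ne w_e\in M,\qquad\lambda_e\in\CC^*,\qquad\langle w_e,v_e\rangle=0\qquad(e\in\cE).$$
For $n\in\ZZ_{\ge0}^{\cE}$, put $v(n)=\sum n_ev_e$. Let $\omega$ be the invariant volume form on $T$.

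\begin{defn}\label{d:curve}
Let $\zeta_1,\dots,\zeta_r\in\CC$ be distinct marked points, and let $p_1,\dots,p_r\in N$ satisfy $\sum p_\alpha+v(n)=0$. A {\it curve of type} $(p,n)$ is a rational map $\PP^1\dashrightarrow T$,
\begin{equation}\label{e:curve}
\varphi(\zeta)=t\prod_\alpha(\zeta-\zeta_\alpha)^{p_\alpha}\prod_l(\zeta-\eta_l)^{v_l},
\end{equation}
such that $\chi^{w_l}(\varphi(\eta_l))=\lambda_l$ for all $l$. Here $t=\varphi(\infty)$, and the $\eta_l$ are distinct from each other and from the marked points. They are unordered, $n_e$ of them carry the label $e$, and $v_l,w_l,\lambda_l$ are the data of the label of $\eta_l$.
\end{defn}

\begin{lem}\label{l:form}
In a family of curves, consider the form $\varphi(\zeta)^*\omega$ on the base as a function of $\zeta$. It has no pole at the $\eta_l$, or at a marked point which does not move. If all marked points are fixed, it equals $t^*\omega$, and the scheme of curves of a given type is finite and \'etale over a dense open set of $t\in T$.
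\end{lem}

\begin{proof}
Near $\eta_l$, write $d\log\varphi=-v_l\,d\eta_l/(\zeta-\eta_l)+\rho(\zeta)$ with $\rho$ regular. The pole of $\varphi(\zeta)^*\omega$ is at most simple. Since $\langle w_l,v_l\rangle=0$, its residue is divisible by $d\eta_l\wedge\langle w_l,\rho(\eta_l)\rangle$. Differentiating $\chi^{w_l}(\varphi(\eta_l))=\lambda_l$ shows that $\langle w_l,\rho(\eta_l)\rangle$ is a multiple of $d\eta_l$, so the residue vanishes. A fixed marked point contributes nothing to $d\log\varphi$. If all of them are fixed, the form is therefore constant in $\zeta$.

At a general point of a component dominating $T$, choose tangent vectors $\delta_i$ that map to a basis at $t$. Then the $\delta_i\log\varphi(\zeta)$ form a basis for general $\zeta$. If a Zariski tangent vector $\delta$ kills $t$, replacing any $\delta_i$ by $\delta$ gives determinant zero. Hence $\delta\log\varphi=0$, and so $\delta\eta_l=0$ for all $l$.
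\end{proof}

Fix $x\in N_\RR$ such that $\langle m,x\rangle\ne0$ for all nonzero $m\in M$. For a complex vector space $A$, let $A\{t\}$ be the space of series $\sum_{m\in M_\QQ}c_mt^m$, $c_m\in A$, in which $\val t^m:=\langle m,x\rangle$ tends to $+\infty$. Let $A\{t\}_+$ be the part of positive valuation. The field $\CC\{t\}$ is complete and algebraically closed, and $t$ is the generic point of $T$ with values in it.

\begin{defn}\label{d:disc}
A {\it disc} of type $(p,n)$, $p\in N$, with background $g\in T(\CC[[y]])$ is an expression
$$\Phi=g\,t\,y^p\prod_l(y-\eta_l)^{v_l}\,e^{\psi},\qquad\psi\in N\otimes\CC[[y]]\{t\}_+,$$
where the $\eta_l\in\CC\{t\}_+$ are distinct, nonzero and labelled as before, and $\chi^{w_l}(\Phi)=\lambda_l$ at $y=\eta_l$. It is {\it reduced} if $g=1$ and $\psi=0$. Put
$$\vartheta^x_p=\sum_n\#\{\text{reduced discs of type }(p,n)\}\;a^nz^{p+v(n)}.$$
\end{defn}

Let $\Tr:\CC[N][[a]]\to\CC[[a]]$ be the coefficient of $z^0$.

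\begin{thm}\label{t:theta}
The coefficients of $\vartheta^x_p$ are finite. For any $x$, any marked points and general $t$,
$$\Tr(\vartheta^x_{p_1}\cdots\vartheta^x_{p_r})=\sum_n\#\{\text{curves of type }(p,n)\text{ with }\varphi(\infty)=t\}\;a^n.$$
\end{thm}

\begin{proof}
By Lemma~\ref{l:form}, we may count curves over $\CC\{t\}$.

First, we show that every $\eta_l$ is congruent to a marked point modulo $\CC\{t\}_+$. For a closed ball $U\subset\CC\{t\}$, let $x(U)\in N_\RR$ be the valuation of $\varphi$ at a generic point of $U$, and let $v(U)=\sum_{\eta_l\in U}v_l$. We claim that if $U$ contains some $\eta_l$ and no marked point, then some nonzero $m\in M$ kills both $x(U)$ and $v(U)$. For a small ball around $\eta_l$, take $m=w_l$. As $U$ grows, $x(U)$ moves parallel to $v(U)$ until several such balls $U_i$ merge. At that moment all their forms $m_i$ kill $x(U)$. If the $m_i$ are proportional, they also kill $\sum v(U_i)$. Otherwise a nonzero combination of two of them does. This proves the claim.

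Now let $U$ be the smallest ball that contains the unit ball and all $\eta_l$. Then $x(U)=x$, because $\varphi$ has no zeros or poles outside $U$. By the claim and the choice of $x$, a maximal open subball of $U$ without marked points contains no $\eta_l$. So $U$ is the unit ball, and the $\eta_l$ lie where we said.

Second, let $\xi\in N\otimes\CC[[y]]\{t\}$ have nonnegative valuation, and let $\sigma_\xi$ be the $\CC[[y]]$-linear automorphism $t^m\mapsto t^me^{\langle m,\xi\rangle}$. It takes discs to discs of the same type. Indeed, $y-\sigma_\xi(\eta_l)$ is the product of some $y-\eta'_l$ with a unit congruent to 1. Applying $\sigma_\xi$ and then setting $y=\eta'_l$ is the same as setting $y=\eta_l$ and then applying an embedding of fields. So the equations and inequalities of Definition~\ref{d:disc} are preserved. The $\sigma_\xi$ with $\val\xi>0$ form a group $G$, which preserves backgrounds. Those with $\xi\in N\otimes\CC[[y]]$ normalize $G$ and act transitively on backgrounds. Hence the number of $G$-orbits of discs of a given type does not depend on the background.

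Third, take types $(p_\alpha,n_\alpha)$, and put $y_\alpha=\zeta-\zeta_\alpha$ and $\gamma=\prod_\alpha y_\alpha^{p_\alpha+v(n_\alpha)}$. Let $\Phi_\alpha$ be a disc of type $(p_\alpha,n_\alpha)$ in the variable $y_\alpha$, whose background is the product of the other factors of $\gamma$. Then
$$\Phi_\alpha=t\gamma e^{\psi_\alpha},\qquad\psi_\alpha\in N\otimes\CC((y_\alpha))\{t\}_+.$$
Let $A$ be the space of rational functions vanishing at $\infty$ with poles only at the marked points, so that $\bigoplus_\alpha\CC((y_\alpha))=A\oplus\bigoplus_\alpha\CC[[y_\alpha]]$. There are unique $\sigma_{\xi_\alpha}\in G$ and $\psi\in N\otimes A\{t\}_+$ with $\sigma_{\xi_\alpha}\Phi_\alpha=t\gamma e^\psi$ for all $\alpha$. Indeed, the condition says that $(\xi_\alpha)$ is minus the projection of $(\sigma_{\xi_\alpha}\psi_\alpha)$ to the second summand. This is a fixed point problem for a contraction, since $\val\psi_\alpha>0$. Comparing principal parts, we see that $t\gamma e^\psi$ is the product (\ref{e:curve}) formed from the points $\eta_l$ of the discs $\sigma_{\xi_\alpha}\Phi_\alpha$.

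For one marked point, this says that each orbit with background 1 contains exactly one reduced disc. If $\sum(p_\alpha+v(n_\alpha))=0$, it says that tuples of orbits correspond bijectively to curves having $n_\alpha$ points near $\zeta_\alpha$. Together with the first step, this gives the formula. Finiteness follows by applying it to the two types $(p,n)$ and $(-p-v(n),0)$.
\end{proof}

We have $\vartheta^x_p\equiv z^p$ modulo $(a)$, so the $\vartheta^x_p$ form a topological basis of $\CC[N][[a]]$. The linear map $\vartheta^x_p\mapsto\vartheta^{x'}_p$ preserves the traces of all products, and the trace pairing is nondegenerate. Therefore this map is an isomorphism of algebras. We obtain one algebra $R$ with a trace and with elements $\vartheta_p$, together with a {\it chart} $R\cong\CC[N][[a]]$ for every $x$.

Call a Laurent polynomial on $T$ {\it regular} if, for every $e\in\cE$, it has the form $f'+(\chi^{w_e}-\lambda_e)f''$, where the exponents of $f'$ pair nonnegatively with $v_e$ and those of $f''$ pair to $-1$. Its pull-back to a curve or a disc has no poles at the $\eta_l$.

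\begin{lem}\label{l:bound}
Let $F$ be regular, and let $\mu$ be its exponent with the smallest $\langle\mu,x\rangle$. Then every exponent $p'$ of $\vartheta^x_p$ satisfies $\langle\mu,p'\rangle\ge\min\langle m,p\rangle$, where $m$ runs over the exponents of $F$.
\end{lem}

\begin{proof}
Let $\Phi$ be a reduced disc of type $(p,n)$. The term $\chi^\mu(\Phi)$ dominates $F(\Phi)$ at a generic point of the unit ball. So the number of zeros minus poles of $F(\Phi)$ in the open unit ball is $\langle\mu,p+v(n)\rangle$. The only possible pole is $y=0$, where the order is at least $\min\langle m,p\rangle$.
\end{proof}

The last lemma of this section will be needed in Section~\ref{s:5}.

\begin{lem}\label{l:coll}
Consider curves depending holomorphically on $t$, in an open subset of $T$, and on a small parameter $s\ne0$, with marked points independent of $t$. Let $y$ be an affine coordinate on the line, depending only on $s$, in which the marked points in $|y|\le1$ are constant. Assume that $\varphi$ extends to $s=0$ as a holomorphic map to $T$ near $|y|=1$, and that the $\eta_l(t,s)$ in $|y|<1$ extend holomorphically. Then none of these $\eta_l$ becomes identically equal at $s=0$ to another one, or to a marked point.
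\end{lem}

\begin{proof}
By Lemma~\ref{l:form}, the form $\varphi(y)^*\omega$ on the $(t,s)$-space is holomorphic for $|y|\le1$ and $s\ne0$. By Cauchy's formula it extends to $s=0$. Its restriction to a slice $s={\rm const}$ is $t^*\omega$. So its kernel is spanned by a holomorphic field $\partial_s+\xi(t,s,y)$, with $\xi$ tangent to $T$, and this field kills $\varphi$. It is then tangent to each hypersurface $y=\eta_l(t,s)$, and obviously to the hypersurfaces $y={\rm const}$. Each of these is swept out by the flow from its intersection with $s=0$. Thus two of them that agree at $s=0$ coincide, contrary to Definition~\ref{d:curve}.
\end{proof}

\section{The complete family of deformations.}\label{s:3}

In this section, we use theta functions to deform the homogeneous coordinate ring of a projective embedding of $\pp^\circ$. This will prove part (a) of Theorem~\ref{t:main} and give one period of the family.

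Return to the notation of Section~\ref{s:1}. Let $H=\sum\delta(\mu)D_\mu$, $\delta(\mu)>0$, be a sufficiently ample Cartier divisor on $\pp^\circ$, where $\mu$ runs over $\partial\Delta\cap M$. Along a special edge, the numbers $\varepsilon_j=\delta(\mu_j)-\delta(\mu_{j-1})$ strictly increase. We apply Section~\ref{s:2} to the lattice $N\oplus\ZZ$, giving $e=(v,j)\in\cE$ the data
\begin{equation}\label{e:data}
v_e=(v,0),\qquad w_e=(w_\theta,\varepsilon_j),\qquad\lambda_e=\lambda_{\theta,j}.
\end{equation}
Let $s$ be the new coordinate on the torus. The algebra $R$ is topologically graded by the summand $\ZZ$, with pieces $R_i$.

The traces of products of theta functions are polynomials in $a$. To see this, replace $\lambda_{\theta,j}$ by $\lambda_{\theta,j}s^{-\varepsilon_j}$ in the $f_m$. These polynomials and $s$ are regular, so their degrees on a curve of type $(p,n)$ are bounded in terms of $p$. By Lemma~\ref{l:trdeg}, applied over $\CC(s)$, every character is algebraic over the field that they generate. So its degree on a curve through a general point is bounded too, and this bounds $n$.

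For $i,d\ge0$, let $S_{i,d}\subset R_i$ be the $\CC[[a]]$-span of the finitely many $\vartheta_{(p,i)}$ with
\begin{equation}\label{e:ineq}
\langle\mu,p\rangle+i\,\delta(\mu)+d\ge0\quad\text{for all }\mu.
\end{equation}

\begin{pr}\label{p:ring}
We have $S_{i,d}S_{i',d'}\subset S_{i+i',d+d'}$. The structure constants are rational functions of $a$, regular at $0$. At $a=0$, the ring $\bigoplus S_{i,d}$ becomes $\bigoplus H^0(\pp^\circ,iH-dK_{\pp^\circ})$.
\end{pr}

\begin{proof}
Let $F$ be the polynomial supported on $\partial\Delta$ that has the term $s^{\delta(\mu)}\chi^\mu$ for each $\mu$ not interior to a special edge, and whose part on a special edge is
$$s^{\delta(\mu_0)}\chi^{\mu_0}(1-c\,s^{\varepsilon_k}\chi^w)\prod_{j<k}(1-\lambda_{\theta,j}^{-1}s^{\varepsilon_j}\chi^w).$$
The constant $c$ is chosen to give the right coefficient at $\mu_k$. Then $F$ is regular, and the coefficient of every $\chi^\mu$ has order exactly $\delta(\mu)$ in $s$. Since $H$ is ample, for each $\mu$ there is a general $x_\mu\in N_\RR\times\{1\}$ at which $(\mu,\delta(\mu))$ is the lowest exponent of $F$.

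By Lemma~\ref{l:bound}, an element of $S_{i,d}$ has the following property: for each $\mu$, all its exponents in the chart $x_\mu$ satisfy the $\mu$-th inequality (\ref{e:ineq}). Conversely, an element of $R_i$ with this property lies in $S_{i,d}$. Indeed, its terms of lowest order in $a$ are the same in all charts, so they can be removed by subtracting an element of $S_{i,d}$, and we can continue by induction. This description of $S_{i,d}$ is multiplicative.

To find a product, it is enough to pair it with the $\vartheta_{(-p,-i)}$, for $(p,i)$ in the relevant finite set (\ref{e:ineq}). This gives a linear system with polynomial coefficients, whose matrix is the identity at $a=0$. The last statement is clear.
\end{proof}

By the graded Nakayama lemma, these rings are finitely generated. Thus $\mathcal P=\Proj\bigoplus_iS_{i,0}$ is a flat projective deformation of $\pp^\circ$ over a Zariski neighborhood of $a=0$. The module $\bigoplus_iS_{i,1}$ defines a line bundle $\mathcal L$ deforming $-K_{\pp^\circ}$, and the elements of $S_{0,1}$ are sections of it. Put
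\begin{equation}\label{e:family}
W=\sum_ub_u\vartheta_{(u,0)},\qquad\mathcal Y=\{W=1\}\subset\mathcal P,\qquad\varpi(a,b)=\sum_{r\ge0}\Tr(W^r),
\end{equation}
and let $B$ be the open set of $(a,b)$ over which $\mathcal Y$ is smooth.

\begin{proof}[Proof of Theorem~\ref{t:main}(a)]
Varying $b$ gives the image of the sections of the normal bundle of $X^\circ$. By Proposition~\ref{p:mav}, it is enough to show that, on the smooth locus of $\pp^\circ$, the Kodaira-Spencer class of $\mathcal P$ in the direction $a_{v,j}$ is $\pm(c_{v,j}-c_{v,j-1})$.

A reduced disc of type $(p,n)$ with a single point $\eta$, labelled by $e=(v,j)$, is a solution of $t^{w_e}\eta^{\langle w_e,p\rangle}=\lambda_e$ with $\val\eta>0$. There are $|\langle w_e,p\rangle|$ solutions if $\langle w_e,p\rangle$ and $\langle w_e,x\rangle$ have opposite signs, and none otherwise. So, to first order in $a_e$, two charts agree if they lie on the same side of $w_e^\perp$. Otherwise they differ on $R_0$ by $\pm a_ez^v\partial_w$.

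By the proof of Proposition~\ref{p:ring} and flatness, the chart $x_\mu$ trivializes $\mathcal P$ and $\mathcal L$, formally in $a$, on the union of the torus and the open orbit of $D_\mu$. The field $z^v\partial_w$ is regular along $D_\mu$ for $\mu\notin\theta$, and $\langle w_e,x_{\mu_i}\rangle<0$ exactly for $i\ge j$. Hence, outside codimension two and up to sign, our class is given by the principal parts of $z^v\partial_w$ along $D_{\mu_j},\dots,D_{\mu_k}$. Along the same divisors, $c_{v,j}$ is given by the principal parts of $z^v\partial_{\mu_j}$, and $c_{v,j-1}$ by those of $z^v\partial_{\mu_{j-1}}$. We have $w=\mu_j-\mu_{j-1}$, and restriction to the complement of a subset of codimension two is injective on $H^1$ of a vector bundle. This finishes the proof.
\end{proof}

\begin{pr}\label{p:period}
There are an algebraic family $\Omega$ of holomorphic $3$-forms on $\mathcal Y$ and a holomorphic function $\nu(a)$, $\nu(0)\ne0$, such that $\nu\varpi$ is a period of $\Omega$ for small $(a,b)$.
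\end{pr}

\begin{proof}
Since $H^1(\pp^\circ,\cO)=0$, the bundle $K_{\mathcal P/\{a\}}\otimes\mathcal L$ has an algebraic generator $\Omega_4$ near $a=0$. Let $\Omega$ be the residue of $\Omega_4/(1-W)$. The changes of charts on $R_0$ preserve the constant term, so they preserve the invariant form $d\log z$. In the chart $x_\mu$ this form generates $K_{\mathcal P/\{a\}}\otimes\mathcal L$ along $D_\mu$. Hence $\Omega_4=\nu(a)\,d\log z$ with $\nu\in\CC[[a]]$ invertible.

Transport the compact torus $\{|z|=1\}$ to the nearby fibers of $\mathcal P$. For small $(a,b)$, the integral of $\Omega_4/(1-W)$ over it is holomorphic, with Taylor series $(2\pi i)^4\nu\varpi$. Setting $b=0$ shows that $\nu$ converges. The torus bounds in the smooth locus of $\mathcal P_a$. So it is homologous, in the complement of the hypersurface, to a tube over a 3-cycle.
\end{proof}

On the curves counted by $\varpi$, the coordinate $s$ is constant. Thus $\varpi$ counts curves in $T$ itself, with all $p_\alpha\in\partial\Delta^*$, for the data $(v,w_\theta,\lambda_{\theta,j})$ with very general constants. From now on, curves of a given type are understood in this sense.

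\begin{ex}
For hypersurfaces of degree 12 in $\PP(1,1,1,3,6)$, there is one special edge. It has $k=2$, $\chi^w=x_5/x_4^2$, and one special point $v$. The points $\eta_l$ do not enter $\chi^w(\varphi)$, so they are just a subset of the solutions of $\chi^w(\varphi)=\lambda$. If we set $b_u=0$ for $u$ interior to facets, we get
$$\varpi=\sum_{m,e,n\ge0}\frac{(3m+3d+e)!}{m!^3\,d!\,(2d)!\,e!}\binom{2d}{n}(b_1b_2b_3)^m(b_4b_5^2)^d\,b_v^e\,a^n,\qquad d=3m+e+n.$$
With several special edges, the equations for the $\eta_l$ are in general coupled.
\end{ex}

\section{A weak Fano ambient space.}\label{s:4}

We now embed a birational model of $X$ into a fourfold that carries all of its divisor classes and in which it is a nef anticanonical divisor.

Let $\psi$ be the function on $\partial\Delta^*$ which, on each face, is the least concave majorant of the indicator function of the special points. Choose the fan of $\pp$ so that $\psi$ is linear on its simplices. The heights $1-\epsilon\psi(u)+\epsilon^2|u|^2$, slightly perturbed, give such a fan. This replaces $X$ by a birational model. We regard $\pp$ as a smooth stack; its stacky points are torus fixed points.

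Blow up successively the surfaces $Z_{v,j}$, $(v,j)\in\cE$, or rather their strict transforms. Locally $Z_{v,j}=\{x_v=y=0\}$, where $y=\chi^w-\lambda_{\theta,j}$, and after this blow-up the strict transform of another center is $\{x_{v'}=y/x_v=0\}$. So all centers are smooth. Call the result $\tilde\pp$, and the exceptional divisors $E_e$, $e\in\cE$. Each center is a divisor in $X$. Hence $X$ is not changed, it remains anticanonical, and $E_{v,j}|_X=Z_{v,j}$. The polynomials $f_m$ vanish on the centers and give sections of $-K_{\tilde\pp}=-K_\pp-\sum E_e$. The divisor $D$ of the section $f_0=1$ is the strict transform of the toric boundary.

\begin{lem}\label{l:base}
Let $C\subset\bar\pp$ be an irreducible curve on which all $f_m$ vanish. Then the generic point of $C$ lies in the orbit of a facet ${\rm conv}(\theta,\theta')$, where $\theta,\theta'$ are skew special edges lying in parallel planes at lattice distance one. The curve is a component of $\{\chi^w=\lambda_{\theta,j},\ \chi^{w'}=\lambda_{\theta',j'}\}$ with $j<k$, $j'<k'$.
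\end{lem}

\begin{proof}
Let $\Gamma$ be the face whose orbit contains the generic point of $C$. Clearly $\dim\Gamma\ge2$. Every lattice point $m\in\Gamma$ lies on a special edge of $\Gamma$, since otherwise $f_m$ restricts to a monomial. In particular $\Gamma\ne\Delta$. The special edges of $\Gamma$ form a graph with $n$ vertices and $c\le n/2$ components, where $n$ is the number of vertices of $\Gamma$.

Fix a point of the orbit and a rooted spanning forest of this graph. Going from the leaves to the roots, the equation $f_m=0$ at each non-root vertex is a nontrivial condition on the constants $\lambda$ of the edge joining $m$ to its parent. So the common zeros of the $f_m$ have codimension at least $n-c$ in the orbit, for general $\lambda$. Since $n>\dim\Gamma$, a curve can occur only if $\dim\Gamma=3$, $n=4$ and $c=2$. Then $\Gamma={\rm conv}(\theta,\theta')$, and $C$ has the stated equations.

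Suppose that the lattice distance $d$ is at least 2. Projection along $w$ maps $\Gamma$ to a lattice triangle of height $d$, whose base is the image of $\theta'$. At distance $i=\lfloor d/2\rfloor$ from the apex, the slice of the triangle has end points in $\frac1d\ZZ$ and length at least $2i/d\ge1-1/d$. So it contains a lattice point. The fiber of $\Gamma$ over this point has length $k(1-i/d)\ge1$. Thus $\Gamma$ has a lattice point outside $\theta\cup\theta'$, a contradiction.
\end{proof}

We call the strict transforms of these finitely many curves {\it lines}. They lie in $X$ and have degree 1 for $-K_\pp$.

\begin{lem}\label{l:lines}
The lines are disjoint smooth rational curves with normal bundle $\cO(-1)^3$ in $\tilde\pp$ and $\cO(-1)^2$ in $X$.
\end{lem}

\begin{proof}
Let $u$ be the vertex of $\Delta^*$ dual to the facet. A line is the closure of an orbit, in $D_u$, of a primitive one-parameter subgroup $\bar v\in N/\ZZ u$. It lies inside the angle of $\theta^*$ at $u$. For $m\in\theta$ and an interior lattice point $m'\in\theta'$, the integral form $m'-m$ is positive on this angle and equals 1 at $\bar v$. So $\bar v$ is a ray of every unimodular subdivision of the angle, and is the image of a neighbor $v\in\theta^*$ of $u$. The function $\psi$ is linear on $[u,v]$, vanishes on $\partial\theta^*$, and is positive inside $\theta^*$. Hence $v$ is special. In the same way, $-\bar v$ is the image of a special point $v'\in\theta'^*$.

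The line meets $D_v$ and $D_{v'}$ transversally, so it has degree $-1$ on $D_u$. Therefore the lines of this facet are distinct curves $\PP^1\times\{{\rm point}\}$ in the open set ${\rm Tot}(\cO_{\PP^1}(-1))\times(\CC^*)^2$ of $\pp$. Lines of other facets do not meet them. The functions $\chi^w,\chi^{w'}$ are \'etale coordinates on the second factor, and the blow-ups of $Z_{v,j}$ and $Z_{v',j'}$ twist the two trivial normal directions by $\cO(-1)$. Finally, $X$ has degree $-1$ on the line, which gives the normal bundle in $X$.
\end{proof}

Blow up the lines, and contract each exceptional divisor $F_i\cong\PP^1\times\PP^2$ to $\PP^2$. Let $V$ be the result of these standard flips, and put $L=-K_V$. The strict transform $X^+\in|L|$ of $X$ is its flop along the lines. We keep the names $D$, $D_u$, $E_e$ for the strict transforms in $V$.

\begin{pr}\label{p:V}
The smooth stack $V$ has projective coarse space, $L$ is nef and is pulled back from it, and $H^2(V,\QQ)\to H^2(X^+,\QQ)$ is onto.
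\end{pr}

\begin{proof}
The coarse space is Gorenstein, and surjectivity follows from Section~\ref{s:1}. Nefness may be tested on curves in $X^+$. On the flopped curves $L$ has degree 1. Any other curve is the strict transform of some $C\subset X$.

If $C$ is not contracted in $\bar\pp$, some $f_m$ does not vanish on it, by Lemma~\ref{l:base}. Suppose that $C$ is contracted and meets no line. Then its degree is $-\sum_eE_e\cdot C$. This is zero unless $C$ lies over some $p_{\theta,j}$ with $j<k$, and in that case it is nonnegative because $\psi$ is concave on $\theta^*$. Suppose finally that $C$ is contracted and meets a line. If $C\not\subset D$, its degree is nonnegative. If $C\subset D$, then $C=D_u\cap Z_{v,j}$ in the notation of the last proof, up to exchanging $\theta$ and $\theta'$. For an end point $m$ of $\theta'$, the section $f_m$ restricts to a unit times $\prod_{j'<k'}(\chi^{w'}-\lambda_{\theta',j'})$ at the generic point of $C$, because $\langle m,u\rangle=-1$ and $\langle m,v\rangle=0$. This is not zero. So $L$ is nef.

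Let $A$ be ample on $\tilde\pp$, with strict transform $A^+$ on $V$. On the common blow-up, $A^++nL$ becomes $A+\sum(A\cdot C_i)F_i+nL$, where the $C_i$ are the lines. This is the sum of an ample class, a nef class and an effective divisor supported on the $F_i$. For large $n$, the class $A^++nL$ is ample on the planes $\PP^2$. Hence it is nef, and big on every subvariety. It is ample by the Nakai-Moishezon criterion.
\end{proof}

\section{Counting curves through a point.}\label{s:5}

The goal of this section is to identify $\varpi$ with a generating series of Gromov-Witten invariants of $V$. The two differ by contributions of curves of $L$-degree zero, which we show amount to a change of variables.

For a curve class $\beta$ on $V$, write $q^\beta=\prod a_e^{E_e\cdot\beta}\prod b_u^{D_u\cdot\beta}$. Let $\Lambda$ be the Novikov ring of $V$, formed using a strictly convex rational polyhedral cone that contains the effective classes. Let $\mathfrak m\subset\Lambda$ consist of the series without constant term in which every $\beta$ has $L\cdot\beta=0$. With $\ell=L\cdot\beta$ and the cotangent class $\psi_1$, put
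$$I_0(q)=1+\sum_{\ell\ge2}\ell!\,\langle[{\rm pt}]\,\psi_1^{\ell-2}\rangle_{0,1,\beta}^V\;q^\beta.$$

\begin{thm}\label{t:period}
There is a homomorphism $\varrho$ from the lattice of curve classes to $1+\mathfrak m$ such that $I_0(q)=\varpi(\tilde q)$, where $\tilde q^\beta=\varrho(\beta)q^\beta$.
\end{thm}

We will use repeatedly that a rational curve through a very general point $t\in T$ meets $D$ in at least two points of its normalization. Indeed, $\omega$ is regular on $V\setminus D$ and has logarithmic poles. A dominant family of curves meeting $D$ at most once would pull it back to a nonzero top form with at most one simple pole on each member, which is impossible.

Following \cite{g}, consider the stack $\mathcal G_\beta$ of genus zero stable maps to $V\times\PP^1$ of class $(\beta,1)$. Such a map consists of a main component $\varphi:\PP^1\to V$ and of trees attached to it. Let $\mathcal G^\circ_\beta$ be the open part where no tree is attached at $\infty$ and $\varphi(\infty)\in T$. Its virtual dimension is $\ell+4$. There is a morphism
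$$\pi:\mathcal G^\circ_\beta\to{\rm Sym}^\ell(\CC)\times T$$
which records $\varphi(\infty)$ and the divisor $\varphi^*D+\sum(L\cdot C)\,\zeta_C$, where the tree $C$ is attached at $\zeta_C$. To construct it, twist $L$ by the universal trees, taken with multiplicities $L\cdot C\ge0$. The twisted bundle and its section $f_0$ descend to $\PP^1$.

\begin{lem}\label{l:deg}
For very general $t$, the map $\pi$ is proper over ${\rm Sym}^\ell(\CC)\times\{t\}$. Its virtual degree is the coefficient of $q^\beta$ in $I_0$.
\end{lem}

\begin{proof}
Suppose that a one-parameter family, whose divisors converge in ${\rm Sym}^\ell(\CC)$, acquires a tree at $\infty$. Some nonconstant component $C$ of this tree passes through $t$. Near the tree, the pull-back of $D$ is a vertical effective divisor not containing $C$. On each subtree hanging from $C$, away from the main component, it is nef and supported on a negative definite configuration. So it vanishes there. Then $C$ meets $D$ at most once, a contradiction.

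Now let $\CC^*$ scale $\PP^1$, with equivariant parameter $\hbar$. For $\beta\ne0$, the fixed locus over $t$ is the space of one-pointed stable maps through $t$, with normal Euler class $\hbar(\hbar-\psi_1)$. The weights on ${\rm Sym}^\ell(\CC)$ are $\hbar,2\hbar,\dots,\ell\hbar$. The virtual localization formula gives the result.
\end{proof}

\begin{lem}\label{l:fiber}
Over a very general point $(\sum\zeta_\alpha,t)$, the main components that occur, for all $\beta$, are exactly the curves of Definition~\ref{d:curve} with $p_\alpha\in\partial\Delta^*$. All trees have $L$-degree zero. A curve of type $(p,n)$ has class $q^\beta=a^n\prod b_{p_\alpha}$.
\end{lem}

\begin{proof}
The divisor $\varphi^*D$ is reduced. So $\varphi$ avoids the stacky points, where every arc meets $D$ with multiplicity at least 2. Since $\varphi$ passes through $t$, it is free, and it moves in a smooth family of dimension $\deg\varphi^*D+4$. Hence it is a general member of this family, and $(\varphi^*D,t)$ determines it up to finitely many choices.

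A tree of positive degree would have degree 1 and be attached at some $\zeta_\alpha\notin\varphi^*D$. But this $\zeta_\alpha$ is independent of $\varphi$, so $\varphi(\zeta_\alpha)$ is a very general point and lies on no rational curve of degree at most 1.

A general free curve meets the divisors $D_u$ and $E_e$ transversally and at general points (see \cite[II.3]{k2}). This gives (\ref{e:curve}), with $\varphi(\eta_l)\in E_e$ for a point labelled by $e$. Conversely, take a curve of type $(p,n)$. At $\eta_l$ it passes through the center of the blow-up transversally to $D_v$, so it lifts to $E_e\setminus D$. By Lemma~\ref{l:form}, its leading coefficient at $\zeta_\alpha$ is a general point of $T$. So it meets $D_{p_\alpha}$ transversally at a general point.
\end{proof}

In such a fiber, the maps with a given main component $\varphi$ form an open and closed subset. Summing the virtual degrees of these subsets over the total class $\gamma$ of the trees, with weight $q^\gamma$, we get a series $\varrho(\varphi)\in1+\mathfrak m$. It depends only on the irreducible component of $\Hom(\PP^1,V)$ containing $\varphi$. By the two lemmas, $I_0$ is the sum of $\varrho(\varphi)q^{[\varphi]}$ over all curves $\varphi$. By Theorem~\ref{t:theta}, $\varpi$ is the sum of $q^{[\varphi]}$. It remains to study $\varrho$.

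\begin{lem}\label{l:mult}
Let $\varphi_1,\varphi_2$ be general curves as above, glued at a general point $\varphi_1(\zeta_*)=\varphi_2(\infty)$. If $\varphi$ is a general smoothing of the union, then $\varrho(\varphi)=\varrho(\varphi_1)\varrho(\varphi_2)$.
\end{lem}

\begin{proof}
Let $\zeta_\alpha$ and $\zeta'_\alpha$ be the marked points of $\varphi_1$ and $\varphi_2$. Let $C_s$ be the line marked by the $\zeta_\alpha$ and the $\zeta_*+s\zeta'_\alpha$; it degenerates to a union $C_0$ of two lines. Consider stable maps to $V\times C_s$, of class $[\varphi_1]+[\varphi_2]+\gamma$ and degree one over $C_s$, whose contracted components have $L$-degree zero and avoid $\infty$ and the node. For these, the section $f_0$ descends to $C_s$. Require that it vanish at the marked points and that $\infty$ map to $t$. We get a family of relative virtual dimension zero over the $s$-disc.

In its central fiber, the maps with main part $\varphi_1\cup\varphi_2$ form a compact open subset $\mathcal K$. By the splitting axiom, the virtual degree of $\mathcal K$ is the coefficient of $q^\gamma$ in $\varrho(\varphi_1)\varrho(\varphi_2)$. For $\gamma=0$, $\mathcal K$ is a reduced point, so it has a unique deformation $\varphi_s$. Maps with main component $\varphi_s$ specialize into $\mathcal K$. By conservation of the virtual degree, it is enough to show that no other maps do.

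Let $\varphi'_s$ be the main components of a family specializing into $\mathcal K$. By Lemma~\ref{l:fiber}, they have the form (\ref{e:curve}), with $\eta_l$ algebraic in $(t,s)$. Since $t$ is general, after replacing $s$ by a root we may assume that the $\eta_l$ extend to $s=0$, for all nearby $t$. They stay away from $\infty$ and from the node, where the limit map takes values in $T$. Apply Lemma~\ref{l:coll} in small discs on either component of $C_0$. It shows that the limits of the $\eta_l$ are distinct and differ from the marked points. Hence $\varphi'_s$ has the same class as $\varphi_1\cup\varphi_2$, and converges to it without bubbling. So $\varphi'_s=\varphi_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:period}]
Assume first that the lattice points of $\Delta^*$ generate $N$. Let $\beta$ have $D_u\cdot\beta\ge\sum n_e$ for all $u$, where $n_e=E_e\cdot\beta\ge0$. Then the curves of class $\beta$, with moving marked points, form an irreducible family. Indeed, write
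$$\varphi=t\prod_uP_u(\zeta)^u\prod_l(\zeta-\eta_l)^{v_l},$$
with $P_u$ monic of degree $D_u\cdot\beta$. For fixed $t$ and $\eta$, the values $P_u(\eta_l)$ are independent affine functions of the coefficients. The $l$-th equation prescribes the value of the primitive monomial $\prod_uP_u(\eta_l)^{\langle w_l,u\rangle}$, so the solutions form a smooth irreducible variety.

Now glue to $\varphi$ a curve with $n=0$ and large degree on every $D_u$. By Lemma~\ref{l:mult}, $\varrho(\varphi)$ depends only on $[\varphi]$, and it is multiplicative. It extends to all classes because $1+\mathfrak m$ is divisible.

If the lattice points generate a proper sublattice $N'$, apply the same argument to the lifts of the curves to the covering torus $N'\otimes\CC^*$. There each label $e$ splits into finitely many labels, permuted transitively by $N/N'$. We obtain an $N/N'$-invariant homomorphism on the refined classes. Since $1+\mathfrak m$ is torsion free, it factors through the original classes.
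\end{proof}

\section{Matching the periods and the Gromov-Witten invariants.}\label{s:6}

So far, we know that one period of $\mathcal Y$ is a Gromov-Witten series. Here, we show that this period determines the differential equations on both sides, and complete the proof of Theorem~\ref{t:main}.

Put $\log q=\sum E_e\log a_e+\sum D_u\log b_u$, and write the small $J$-function of $V$ as $J=e^{\log q/\hbar}\sum q^\beta J_\beta(\hbar)$. For any series $F$ of this shape, define
$$\hat F=e^{\log q/\hbar}\sum_\beta q^\beta\,F_\beta|_{X^+}\prod_{m=1}^{L\cdot\beta}(L+m\hbar).$$
The quantum Lefschetz theorem applies to a smooth zero locus of a nef line bundle pulled back from the coarse space (see \cite{cg,ccit} and \cite[Section~2]{i}). Together with Proposition~\ref{p:V}, it gives
\begin{equation}\label{e:ql}
I(q):=\hat J|_{\hbar=1}=I_0(q)\,J_{X^+}(\tau(q)),\qquad\tau(q)=\log q|_{X^+}+O(q).
\end{equation}
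No curve classes are merged here, because $H^2(V,\QQ)\to H^2(X^+,\QQ)$ is onto.

Replace $b$ by $\kappa b$, where $\kappa$ is a new variable. This multiplies $q^\beta$ by $\kappa^{L\cdot\beta}$ and commutes with $q\mapsto\tilde q$. Let $K$ be the field generated by $\Lambda$, $a$ and $b$.

\begin{lem}\label{l:rank}
The derivatives of $I$ of all orders span a space of dimension $2h+2$ over $K(\kappa)$.
\end{lem}

\begin{proof}
By the hard Lefschetz theorem, $H^2(X^+)$ generates $H^{\rm even}(X^+)$. So some $2h+2$ derivatives of $I$ form a basis over $K((\kappa))$. By Poincar\'e duality, it suffices to show that $\int_{X^+}\hat F(-\hbar)\hat G(\hbar)$ is rational in $\kappa$ whenever $F$ and $G$ are logarithmic derivatives of $J$.

We have $F=Sf$ and $G=Sg$, where $S$ is the inverse fundamental solution of the quantum connection of $V$. By the grading, the classes $f$ and $g$ are polynomials in $\kappa$. Moreover $(S(-\hbar)\,\cdot\,,S(\hbar)\,\cdot\,)$ is the orbifold Poincar\'e pairing.

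Two terms of $F$ and $G$, of $L$-degrees $\ell$ and $\ell'$, enter our integral with the factor $\prod_{m=-\ell}^{\ell'}(L+m\hbar)$, once it is written as a pairing on $V$. This is the factor produced by applying $(\hbar\partial_\kappa)^{\ell+\ell'+1}$ to $\kappa^{L/\hbar+\ell'}$. Hence the coefficient of $\kappa^n$ in the integral equals the coefficient of $\kappa^{-1}$ in
$$\bigl(F(-\hbar),(\hbar\partial_\kappa)^{n+1}G\bigr)=\bigl(f(-\hbar),\nabla^{n+1}g\bigr),\qquad\nabla=\hbar\partial_\kappa+\kappa^{-1}L*.$$
Let $\rho$ be the operator of complex degree, and let $U$ be quantum multiplication by $L$ at $\kappa=1$. By homogeneity,
$$\kappa^\rho\nabla\kappa^{-\rho}=U+Q,\qquad Q=\hbar(\partial_\kappa-\rho/\kappa).$$
The operator $Q$ lowers the exponent of $\kappa$ by one. So only words in $U$ and $Q$ with a bounded number of letters $Q$ contribute. Summing over $n$ turns each run of letters $U$ into $(1-\kappa U)^{-1}$, and the result is rational.
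\end{proof}

\begin{lem}\label{l:irr}
For general $(a,b)$, the local system $H^3(Y_{a,\kappa b},\CC)$ on the punctured $\kappa$-line is irreducible.
\end{lem}

\begin{proof}
By \cite[Proposition~1.13]{de}, it is a direct sum of variations $\mathbb V_i\otimes W_i$, where the $\mathbb V_i$ are non-isomorphic irreducible complex variations of Hodge structure and the $W_i$ are constant. Let the first summand contain the line $H^{3,0}$. The Yukawa coupling $\int\Omega\wedge\partial_\kappa^3\Omega$ is nonzero for $a=0$, where $\kappa\to0$ is the maximal degeneration to the toric boundary (see \cite{ck,i}). So it is nonzero in general, and $\mathbb V_1$ has four nonzero Hodge numbers. It follows that $\dim W_1=1$ and that $\mathbb V_1$ contains $H^{0,3}$. In particular, $\mathbb V_1$ equals its complex conjugate.

An isotypic component varies flatly with $(a,b)$. By Theorem~\ref{t:main}(a), $\mathbb V_1$ therefore contains $F^2$. Being real, it is all of $H^3$.
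\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(b)]
We use the coordinates $\tilde q$ of Theorem~\ref{t:period} and drop the tilde, so that $I_0=\varpi$. Formula (\ref{e:ql}) and Lemma~\ref{l:rank} keep their form. The series $\varpi(a,\kappa b)$ lies in $\CC(a,b)[[\kappa]]$. By Proposition~\ref{p:period} and Lemma~\ref{l:irr}, the series
$$\varpi,\ \partial_\kappa\varpi,\ \dots,\ \partial_\kappa^{2h+1}\varpi$$
are linearly independent over $\CC(a,b,\kappa)$. They remain independent over $K(\kappa)$, as one sees by expanding a relation in a basis of $K$ over $\CC(a,b)$. So the projection to $H^0(X^+)$ is injective on the space of Lemma~\ref{l:rank}. In other words, every differential operator with rational coefficients that kills $\varpi$ also kills $I$.

The Picard-Fuchs system of $\Omega/\nu$ has rational coefficients. Indeed, by Lemma~\ref{l:irr}, $\partial_{a_e}\Omega=P\,\Omega$ in cohomology, for some operator $P$ in $\partial_\kappa$ with rational coefficients. Then $\partial_{a_e}\log\nu=(P\varpi-\partial_{a_e}\varpi)/\varpi$ lies in $\CC(a,b)((\kappa))$ and does not depend on $\kappa$, so it is rational. We conclude that $I$ is a formal solution of this system, whose rank is $2h+2$.

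Let $\mathsf d(a,b)$ be a nonzero polynomial vanishing on the complement of $B$ and on the poles of the system. Identify weights on the variables $a_e,b_u$ with divisors on $V$. There is an open cone of ample weights on which $\mathsf d$ has one and the same lowest monomial. In this cone, choose $h$ integral weights whose restrictions $H_1,\dots,H_h$ form a basis of $H^2(X^+,\QQ)$. They define a monomial map from $(q_1,\dots,q_h)$ to $(a,b)$, which pulls $\mathsf d$ back to a monomial times a unit. So it sends a small punctured polydisc to $B$.

The pulled back system has poles only along the coordinate hyperplanes. The components of $I$ become $2h+2$ linearly independent solutions, which are polynomials in the $\log q_i$ with formal power series coefficients. A system with such a full set of formal solutions has regular singularities, and its formal solutions converge (see \cite{gl}). Thus the components of $I$ are a basis of the periods of $\Omega/\nu$. By (\ref{e:ql}), the components of $J_{X^+}(\tau(q))$ are a basis of the periods of $\Omega/(\nu I_0)$. The monodromy of $H^3$ is symplectic and that of $I$ is unipotent, so $\nu$ has monodromy $\pm1$. Doubling the $H_i$ makes it single valued.

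The derivatives of order at most $3-p$ lie in $F^p$ by Griffiths transversality, and they span it by a dimension count. So the Hodge filtrations agree. For both pairings, $F^p$ is the orthogonal complement of $F^{4-p}$. Hence they differ by a flat endomorphism preserving $F^3$. It acts on $F^3$ by a constant, and it is scalar because $F^3$ generates.
\end{proof}

Finally, we return to an arbitrary choice of the fan.

\begin{cor}
Let $X$ be any of the threefolds of Section~\ref{s:1}. Its genus zero Gromov-Witten potential, in all $h^{1,1}(X)$ variables, converges near the large radius limit. Its quantum connection continues analytically to the Gauss-Manin connection of the complete family $\mathcal Y$ of deformations of $X^\circ$.
\end{cor}

\begin{proof}
By \cite{k1}, $X$ is obtained from $X^+$ by finitely many flops, so it is enough to treat one flop. By \cite{lr}, a flop preserves $N_\beta$ unless $\beta$ is a multiple of the flopping class. These multiples, together with the cubic form, contribute to the three-point functions the expansions of the same rational functions on both sides.

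Convergence on one side bounds the remaining $|N_\beta|$ by the exponential of a linear function of $\beta$. This gives convergence deep in the K\"ahler cone of the other side. The domain of absolute convergence of the common part is a convex tube, so it joins the two regions. Now apply Theorem~\ref{t:main}.
\end{proof}

\end{document}
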